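\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\sq}{\hfill$\square$\medskip}
\newcommand{\rmk}{{\bf Comment.\ }}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
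\def\la{\lambda}\def\La{\Lambda}\def\si{\sigma}\def\ep{\varepsilon}

\title[Fusion for arbitrary root systems]
{Semisimplicity of the fusion procedure for arbitrary root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\small\tableofcontents}

\setcounter{section}{-1}
\section{Introduction}

This paper is devoted to products of intertwining operators of affine and
double affine Hecke algebras, AHA and DAHA, at the points where the factors
have zeros and poles. In type $A$, taking the regularized value of such a
product is the {\em fusion procedure} of \cite{C1}; it constructs irreducible
modules from Zelevinsky's segments. Cherednik and Schneider \cite{CS} studied
non-gatherable triples as an obstacle to extending this technique to other
root systems and to the affine case. We show that the conclusion of the
procedure holds for all root systems, with ``semisimple'' in place of
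``irreducible''.

Namely, consider the module induced from an {\em arbitrary} irreducible module
of a parabolic subalgebra. The orders of vanishing of the intertwining operator
define its Jantzen filtration. We prove that {\em all layers of this filtration
are semisimple} (Main Theorem \ref{MAIN}). The first layer is the image of the
regularized operator. The parameters of AHA can be any nonzero complex numbers,
including unequal ones and roots of unity. For DAHA, the parameters $t$ are
arbitrary and $q$ is not a root of unity.
\smallskip

The theorem transfers to all reductive $p$-adic groups and all irreducible
smooth representations of their Levi subgroups (Theorem \ref{PADIC}). It gives
the following reduction: {\em if the inductions to all Levi subgroups of
relative rank one are irreducible, then the induction to the whole group is
semisimple}. For DAHA, it shows that the Macdonald pairing cuts the polynomial
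representation into semisimple layers (Corollary \ref{POLY}).

Semisimplicity cannot be improved to irreducibility; there is a counterexample
in $D_4$. We do not describe the splitting into irreducible summands
combinatorially, and we do not treat DAHA when $q$ is a root of unity.
\medskip

{\bf The method.}
Near a given weight, the Hecke algebra is an algebra of extensions of perverse
sheaves on a representation $V$ of a reductive group. We work in characteristic
$2$ or $3$, where such a model exists for all parameters. Reduced
decompositions enter only through a count of the roots in their $\la$-sets, so
no roots have to be gathered.

A parabolic subalgebra gives a decomposition $V=V_+\oplus V_0\oplus V_-$. After
the Fourier transform along $V_-$, the inverse of the intertwining operator
becomes the map from the $!$-restriction to the $*$-restriction on $V_0$. Its
elementary divisors are then found from the relative hard Lefschetz theorem,
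separately for each simple perverse sheaf on $V_0$. This last step is what
allows arbitrary inducing modules.
\medskip

{\bf Relation to earlier work.}
For standard modules, the statement is the Hecke algebra counterpart of the
Jantzen conjecture \cite{BB}. In type $A$ it was proved by Suzuki \cite{Su}.
The idea of obtaining it from the Fourier transform and the local hard
Lefschetz theorem of \cite{BL} comes from Grojnowski \cite{Gr} and
Fujita--Hernandez \cite{FH}. The latter paper treats products of fundamental or
cuspidal modules, in any order, over simply-laced quantum loop algebras and
symmetric quiver Hecke algebras. For two irreducible factors in type $A$, one
of which has an irreducible square, the image of the regularized operator is
irreducible \cite{KKKO,LM}. Reductions to pairs of factors are discussed in
\cite{He,GM} for type $A$ and, in special cases, in \cite{LT} for the classical
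groups. To our knowledge, the theorem for general inducing modules and root
systems is new even for equal parameters.

Geometric models of the kind we use go back to \cite{KL,CG,Va}. Separating long
and short roots is due to Kato \cite{Ka}, and using bad characteristic for this
purpose is due to Antor \cite{An}. The generators of the extension algebra are
as in \cite{VV,Sa}. We include the proofs in the generality needed here.

\section{Hecke algebras}

\subsection{Roots and operators}
Let $R$ be a reduced irreducible root system, $W$ its Weyl group and $P$ its
weight lattice. Two cases will be considered in parallel.
\smallskip

(AHA) Here $\cR=R$, $\cW=W$, $\Pi=\{1\}$, and $\La$ is the character lattice of
any root datum with the roots $R$.
\smallskip

(DAHA) Here $\cR=\{\al+\nu_\al j\de\mid \al\in R,\,j\in\Z\}$ as in \cite{CS},
where $\nu_\al=(\al,\al)/2$ equals $1$ for short roots. The group
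$\cW=W\ltimes P$ is the extended affine Weyl group and $\Pi$ is its subgroup of
elements of length zero. We set $\La=P\oplus\frac1m\Z\de$, where
$m(P,P)\subset\Z$. The translation $b\in P$ acts by $x\mapsto x-(x,b)\de$.
\smallskip

The simple roots and reflections are $\al_i$ and $s_i$, and
$\la(w)=\cR_+\cap w^{-1}(\cR_-)$. The group algebra $\CC[\La]$ has the basis
$X_b$, $b\in\La$. Given $t_\al\in\CC^*$ depending only on the length of $\al$,
let
\begin{equation}\label{DL}
c_\al=\frac{1-t_\al X_\al}{1-X_\al},\qquad
T_i=t_{\al_i}+c_{\al_i}(s_i-1).
\end{equation}
In the AHA case, for $\al\in2\La$ we also allow the numerator
$(1-t'X_{\al/2})(1-t''X_{\al/2})$, with $t_\al=-t't''$. This covers the
three-parameter algebras of \cite{Lu1}, upon doubling the roots with even
coroots.

The {\em Hecke algebra} $\cH$ is the algebra of operators on $\CC[\La]$
generated by $X_b$, $T_i$ and $\Pi$. In the DAHA case, $q=X_\de$ is central.
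The $T_i$ satisfy the braid relations, and
\begin{equation}\label{PBW}
\cH=\bigoplus_{w\in\cW}T_w\CC[\La],\qquad
X_bT_w\in T_wX_{w^{-1}b}+\sum_{x<w}T_x\CC[\La];
\end{equation}
see \cite{Lu1,C2}. A {\em weight} is a character $\ga$ of $\CC[\La]$. In the
DAHA case, {\em we always assume that $q(\ga)$ is not a root of unity}. Then the
stabilizer $\cW_\ga$ contains no nonzero translations, so it is finite.

\subsection{The Jantzen filtration}\label{sec:JF}
Let $\xi\in\Hom(\La,\Z)$ be {\em dominant}: $\xi(\al_i)\ge0$ for all $i$, and
also $\xi(\de)>0$ in the DAHA case. Its stabilizer $\cW_\xi$ is finite and
defines the {\em parabolic subalgebra}
$\cH_\xi=\bigoplus_{w\in\cW_\xi}T_w\CC[\La]$. Let $\si$ be an irreducible
$\cH_\xi$-module; it is finite-dimensional.

We set $\cO=\CC[[z]]$ and $K=\CC((z))$. Let $\si_z=\si\otimes\cO$, where $T_w$
acts as before and the action of $X_b$ is multiplied by $e^{z\xi(b)}$. Let
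$$
I_z=\cH\otimes_{\cH_\xi}\si_z,\qquad I=I_z/zI_z=\cH\otimes_{\cH_\xi}\si .
$$
The subscript $K$ will denote the extension of scalars from $\cO$.

By (\ref{PBW}), the action of $\CC[\La]$ on $I_K$ is triangular. The
eigenvalues of $X_b$ coming from the coset $w\cW_\xi$ are constant multiples of
$e^{z\,w\xi(b)}$. Since $w\xi\ne\xi$ for $w\notin\cW_\xi$, the subspace
$\si_K\subset I_K$ is a sum of generalized eigenspaces. Let
$$
\ep:\ I_K\to\si_K
$$
be the projection along the other ones. It is $\cH_\xi$-linear, because the
central subalgebra $\CC[\La]^{\cW_\xi}$ of $\cH_\xi$ separates the two sets of
eigenvalues. By Schur's lemma,
\begin{equation}\label{UNIQUE}
\Hom_{\cH_\xi\otimes K}(I_K,\si_K)=K\ep.
\end{equation}
The {\em Jantzen filtration} $\{I^n,\,n\in\Z\}$ of $I$ consists of the images of
the submodules
\begin{equation}\label{JF}
I_z^n=\{v\in I_z\mid \ep(\cH v)\subset z^n\si_z\}.
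\end{equation}
For AHA, it is the filtration by the order of vanishing of the longest product
of intertwiners; see (\ref{FUSFIL}) below. Definition (\ref{JF}) serves DAHA
too, where there is no longest element.

\begin{maintheorem}\label{MAIN}
Let $\xi$ be dominant and let $\si$ be any irreducible $\cH_\xi$-module.

(i) One has $I^n=I$ for $n\ll0$ and $I^n=0$ for $n\gg0$. All quotients
$I^n/I^{n+1}$ are semisimple $\cH$-modules of finite length.

(ii) Up to a shift of the numbering, the filtration is the same for all
dominant $\xi$ with a given stabilizer.
\end{maintheorem}

The multiplicities in the layers are given by formula (\ref{LAYERS}).

\subsection{Weight spaces}
Let us fix a weight $\ga$ of $\si$ and set
$\cR_\ga=\{\al\in\cR\mid X_\al(\ga)=1\}$. Let $S=\mathrm{Sym}(\La\otimes\CC)$,
with $\La$ in degree $2$. The substitution $X_b=X_b(\ga)e^b$ identifies its
completion $\widehat S$ with the completed local ring at $\ga$.

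For $\be\in\cR$, consider the factors $1-tX_\mu$ of the numerator of $c_\be$
that vanish at $\ga$; here $\mu$ is $\be$ or $\be/2$. Let $e_\be\in S$ be the
product of the corresponding $\mu$. Up to an invertible power series in $\be$,
\begin{equation}\label{CLOC}
c_\be=e_\be/\be\ \text{ for }\be\in\cR_\ga,\qquad
c_\be=e_\be\ \text{ for }\be\notin\cR_\ga.
\end{equation}

Let $\cA$ be the graded linear category with the objects $w\in\cW$ whose
morphisms are the operators on $S$ generated by the following ones:
\smallskip

($a$) the multiplications by $S$, from $w$ to $w$;

($b$) the elements $u\in\cW_\ga$, from $w$ to $uw$, and the identity operator,
from $w$ to $w\pi$ for $\pi\in\Pi$;

($c$) from $w$ to $ws_i$, with $\be=ws_i(\al_i)$: the operator
$e_\be\be^{-1}(1-s_\be)$ if $\be\in\cR_\ga$, and the operator $e_\be$ otherwise.
\smallskip

Let $\cA_0$ be the subcategory obtained by using only the generators with source
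and target in $\cW_\xi$. An $\cA$-{\em module} is a linear functor to vector
spaces. We call it {\em nilpotent} if its values are finite-dimensional and
$\La\subset S$ acts nilpotently on each of them.

\begin{proposition}\label{LOCAL}
(i) The category of $\cH$-modules that are sums of finite-dimensional
generalized weight spaces with the weights in $\cW\ga$ is equivalent to the
category of nilpotent $\cA$-modules. The same holds for $\cH_\xi$, $\cW_\xi\ga$
and $\cA_0$. The induction becomes $\cA\otimes_{\cA_0}-$.

(ii) Let $\si[z]=\si\otimes\CC[z]$ be the $\cA_0$-module where $b\in\La$ acts
as $b+\xi(b)z$ and the generators ($b$), ($c$) act as in $\si$. Then
$\si_z/z^k$ corresponds to $\si[z]/z^k$, compatibly for all $k$.
\end{proposition}

{\em Proof.} This is the completion argument from \cite{Lu1}. For
$y\in\cW\ga$, let $\widehat S_y$ be the completed local ring at $y$. The right
$\widehat S_y$-module $\cH\otimes_{\CC[\La]}\widehat S_y$ is free, and the left
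action of $\CC[\La]$ on it is triangular. By Hensel's lemma, it is a direct sum
over $y'\in\cW\ga$ of free modules $\widehat\cH(y,y')$ of finite rank, where the
left action extends to $\widehat S_{y'}$.

The module $\cH\otimes_{\CC[\La]}\widehat S_y$ pro-represents the generalized
weight space at $y$. Therefore the $\widehat\cH(y,y')$ are the morphisms of a
category, and the $\cH$-modules in (i) are its continuous modules with
finite-dimensional values. Being torsion-free, $\widehat\cH(y,y')$ embeds into
$\bigoplus_{wy=y'}w\,\mathrm{Frac}(\widehat S_y)$. Thus $\widehat\cH$ is the
category of operators between the rings $\widehat S_y$ generated by the
multiplications, by $\Pi$, and by the components of the $T_i$.

We assign to $w\in\cW$ the point $y=w^{-1}\ga$ and identify $\widehat S_y$ with
$\widehat S$ by means of $w$. The coincidences among these points and the
elements of $\Pi$ give the operators ($b$). Let $\be=ws_i(\al_i)$. If
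$\be\in\cR_\ga$, then $T_i-t_{\al_i}$, read from $w$ to $ws_i$, is
$c_\be(1-s_\be)$. Otherwise $c_{\al_i}$ is regular at $y$, and $T_i$ can be
replaced by $c_{\al_i}s_i$, which reads as $c_\be$. By (\ref{CLOC}), these are
the operators ($c$) up to units.

The morphism spaces of $\cA$ are finite over the central subalgebra
$S^{\cW_\ga}$. We see that $\widehat\cH$ is equivalent to the completion of
$\cA$, which gives the equivalence. The same argument works for $\cH_\xi$. The
restriction functors match, so their left adjoints match too. Claim (ii) holds
because the units above are series in $\be$, and $\xi(\be)=0$ for the generators
of $\cA_0$. \sq

\section{The geometric model}

\subsection{Special characteristic}
Let $\Bbbk=\overline{\mathbb F}_p$, where $p=3$ for $G_2$ and $p=2$ otherwise.

\begin{lemma}\label{GV}
There exist a reductive group $G$ over $\Bbbk$, possibly disconnected, and a
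finite-dimensional $G$-module $V$ with the following properties.

(i) A maximal torus $T\subset G$ has the character lattice $\La$, the set of
roots is $\cR_\ga$, and $N_G(T)/T=\cW_\ga$.

(ii) Each weight of $V$ is a multiple of a root from $\cR$ or of $\de$. For
$\be\in\cR$, the product of the weights that are positive multiples of $\be$,
counted with multiplicities, equals $e_\be$.
\end{lemma}

{\em Proof.} Let us begin with AHA. Let $\mathsf G$ be the connected reductive
group over $\Bbbk$ with our root datum. The subsystem $\cR_\ga$ is closed. We
take for $G$ the subgroup generated by the root subgroups $U_\al$,
$\al\in\cR_\ga$, and the preimage of $\cW_\ga$ in the normalizer of $T$.

Let $E_\nu$ be the simple $\mathsf G$-module whose highest weight is the
dominant root $\al$ with $\nu_\al=\nu$. Its nonzero weights are exactly the
roots of this length, each with multiplicity one. For short roots this holds in
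any characteristic. For long roots it holds by our choice of $p$: the module is
the pullback of the short root module under the special isogeny
\cite[\S11]{St}.

To the factors $1-t_\al X_\al$ with $\nu_\al=\nu$ we attach the pair
$(E_\nu,t_\al)$. In the three-parameter case, the long roots give instead the
pairs $(E,t')$ and $(E,t'')$, where $E$ is the vector representation of the
symplectic group; its weights are $\al/2$. Let
\begin{equation}\label{VDEF}
V=\bigoplus_{(E,t)}\ \bigoplus_{\mu:\ tX_\mu(\ga)=1}E_\mu .
\end{equation}
The group $U_\al$ changes weights by multiples of $\al$, so $V$ is $G$-stable.
Property (ii) is clear.
\smallskip

For DAHA, we take $\mathsf G$ simply connected and use the loop group
$\mathsf G(\Bbbk[\zeta^{\pm1/m}])\rtimes\Gm$, where $\zeta$ has the weight
$\de$. Its Weyl group contains $\cW$, and $G$ is defined as above.

Since $q(\ga)$ is not a root of unity, $\Z\cR_\ga$ contains no nonzero multiples
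of $\de$. Hence conjugation by a fractional cocharacter makes all $U_\al$,
$\al\in\cR_\ga$, independent of $\zeta$. The projection of $\cR_\ga$ to $R$ is
stable under its own reflections. The commutator formula can lead out of such a
subset only for two orthogonal short roots, with the constant $\pm2$, or for two
short roots of $G_2$, with the constants $\pm3$. These constants vanish in
$\Bbbk$. Thus $G$ is a reductive group satisfying (i).

In (\ref{VDEF}), we replace $E_\nu$ by $E_\nu[\zeta^{\pm\nu}]$. Its weights are
the affine roots with $\nu_\al=\nu$ and multiples of $\nu\de$. This subspace of
$E_\nu[\zeta^{\pm1/m}]$ is stable under the lifts of $\cW$. Let us check that it
is stable under $U_\al$ for $\al\in\cR$. Suppose that $\mu$ is its weight and
that $\mu+k\al$, $k>0$, is a weight of the ambient space. If both have nonzero
nonaffine parts, then these parts have the same length, and
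$\mu+k\al=s_\al\mu$. Otherwise $\nu_\al=\nu$, and $\al$ changes the coefficient
of $\de$ by a multiple of $\nu$. Finally, $\dim V<\infty$ because $q(\ga)$ is
not a root of unity. \sq

\subsection{The extension algebra}
We use equivariant $\overline{\mathbb Q}_\ell$-complexes for $\ell\ne p$,
identify $\overline{\mathbb Q}_\ell$ with $\CC$, and omit Tate twists. All data
are defined over a finite field, to which the word ``pure'' refers. Over
$\Bbbk$, pure complexes are direct sums of shifted simple perverse sheaves
\cite{BBD,Sun}.

Let $\rho\in\Hom(\La,\Z)$ be positive on all $\al_i$. For $w\in\cW$, let $B_w$
be the Borel subgroup of the identity component of $G$ with the roots
$\cR_\ga\cap w\cR_+$. Let $V_w\subset V$ be the sum of the weight spaces where
$w\rho$ is positive. We set
$$
f_w:\ Z_w=G\times_{B_w}V_w\to V,\qquad \cL_w=f_{w*}\CC.
$$
The variety $Z_w$ is smooth and $f_w$ is proper, so $\cL_w$ is pure. Its
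equivariant cohomology is $H^\bullet_G(Z_w)=S$.

\begin{proposition}\label{EXT}
The action on equivariant cohomology identifies
$\Hom^\bullet_G(\cL_w,\cL_{w'})$ with $\cA(w,w')$.
\end{proposition}

{\em Proof.} This space is the equivariant Borel--Moore homology of
$Z_w\times_VZ_{w'}$, acting by convolution \cite[8.6]{CG}. Let us realize the
generators. The operators ($a$) are the Chern classes. The operators ($b$) come
from the isomorphisms $Z_w\simeq Z_{uw}$ and $Z_w=Z_{w\pi}$ over $V$.

For $w'=ws_i$, let $B'$ be the group generated by $B_w$ and $B_{w'}$. It
preserves $V'=V_w\cap V_{w'}$, which is the positive part of $V$ for a
cocharacter on the wall between $w\rho$ and $w'\rho$. Consider
$$
Z_w\hookleftarrow G\times_{B_w}V'\to G\times_{B'}V'
\leftarrow G\times_{B_{w'}}V'\hookrightarrow Z_{w'} .
$$
The two pullbacks are inclusions of polynomial rings. The first pushforward is
$\pm\be^{-1}(1-s_\be)$ for $\be\in\cR_\ga$ and the identity otherwise. The
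second one is the multiplication by the Euler class of $V_{w'}/V'$, that is, by
$e_\be$. This gives ($c$).

By the Bruhat decomposition, $Z_w\times_VZ_{w'}$ is stratified by the varieties
$G\times_{B_{uw}\cap B_{w'}}(V_{uw}\cap V_{w'})$ for $u\in\cW_\ga$. Their
homology is even. Thus $\Hom^\bullet_G(\cL_w,\cL_{w'})$ has the Hilbert series
of a free $S$-module with generators of degrees
$$
2\dim\frac{V_{w'}}{V_{uw}\cap V_{w'}}-2\dim\frac{B_{w'}}{B_{uw}\cap B_{w'}},
\qquad u\in\cW_\ga.
$$

Given $u$, let us compose $u:w\to uw$ with the generators along a reduced
decomposition of $(uw)^{-1}w'$. The roots $\be$ that occur run once over
$w'\la((uw)^{-1}w')=w'\cR_+\setminus uw\cR_+$. So this operator has exactly the
degree above. It equals $gu+\sum g_{u'}u'$ with rational coefficients, where
$g\ne0$ and
$$
l((u'w)^{-1}w')<l((uw)^{-1}w').
$$
Indeed, choosing $s_\be$ in one of the factors deletes a letter from the
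decomposition. Hence these operators are linearly independent over $S$.
Comparing the Hilbert series, we obtain that they come from a basis and that the
action is faithful. \sq

Let us decompose
\begin{equation}\label{DECOMP}
\cL_w=\bigoplus_F L_F(w)\otimes F,\qquad
L_F(w)=\bigoplus_n\Hom(F,\pH^n\cL_w).
\end{equation}
Here $F$ runs over a finite set of simple equivariant perverse sheaves, since
there are only finitely many pairs $(B_w,V_w)$. The morphisms of positive degree
between the $F$ generate an ideal of $\cA$, and the quotient of $\cA(w,w')$ is
$\bigoplus_F\Hom(L_F(w),L_F(w'))$. This ideal annihilates the irreducible
nilpotent modules, because $\cA(w,w')$ is finite over $S^{\cW_\ga}$. Thus
{\em the $L_F$ are all irreducible nilpotent $\cA$-modules};
cf.\ \cite[8.6.12]{CG}.

\subsection{Induction and restriction}
We now treat $\xi$ as a cocharacter of $T$. Let $G_0$ be its centralizer in $G$
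and $G_+\supset G_0$ the corresponding parabolic subgroup. Let
$V=V_+\oplus V_0\oplus V_-$ according to the sign of $\xi$ on the weights.

The previous section applies to $G_0$, $V_0$ and $\cW_\xi$. It gives varieties
$Z_w^0$ and complexes $\cL^0_w$ for $w\in\cW_\xi$; their morphisms form $\cA_0$.
Let $\cD_0$ be the category of finite direct sums of shifted summands of the
$\cL_w^0$. {\em The simple perverse sheaf from $\cD_0$ corresponding to $\si$
will be denoted by $\tau$.}

Consider the projection and the inclusion
$$
V_0\xleftarrow{\ \kappa\ }V_0\oplus V_+\xrightarrow{\ \iota\ }V .
$$
For a $G_0$-equivariant complex $C$ on $V_0$, let $\Ind C$ be the direct image
of $\kappa^*C$ under the proper map $G\times_{G_+}(V_0\oplus V_+)\to V$. Up to
shifts, the left and the right adjoint of $\Ind$ are
$$
\Res^*=\kappa_!\,\iota^*\quad\text{and}\quad \Res^!=\kappa_*\,\iota^!,
$$
where only the $G_0$-equivariance is kept.

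\begin{lemma}\label{INDRES}
(i) One has $\Ind\cL^0_w=\cL_w$ for $w\in\cW_\xi$. On morphisms, $\Ind$ is the
inclusion $\cA_0\subset\cA$.

(ii) The complexes $\Res^*\cL_w$ and $\Res^!\cL_w$ belong to $\cD_0$ for all
$w\in\cW$.
\end{lemma}

{\em Proof.} Since $\xi$ is dominant, $B_w\subset G_+$ and
$V_w=V_+\oplus(V_w\cap V_0)$ for $w\in\cW_\xi$. This gives the first claim of
(i). The second follows from Proposition \ref{EXT} and the natural isomorphism
$H^\bullet_G(\Ind C)=H^\bullet_{G_0}(C)$.

For (ii) we follow \cite[9.2]{Lu2}. By base change, $\Res^*\cL_w$ is the
$!$-direct image of the constant sheaf on $f_w^{-1}(V_0\oplus V_+)$. The
$G_+$-orbits in $G/B_w$ stratify this variety. The strata are iterated affine
space bundles over the varieties
$G_0\times_{G_0\cap B_{uw}}(V_0\cap V_{uw})$, $u\in\cW_\ga$, compatibly with the
maps to $V_0$. Each of the latter is some $Z^0_{w'}$.

Thus $\Res^*\cL_w$ is an iterated extension of objects of $\cD_0$ that are pure
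of weight zero. So it is pure, and its simple constituents belong to $\cD_0$.
The case of $\Res^!$ follows by Verdier duality. \sq

\section{The Lefschetz argument}

\subsection{The deformation}
The subgroup $\xi(\Gm)$ is central in $G_0$ and acts trivially on $V_0$. The
homomorphisms $(g,s)\mapsto g\xi(s)$ and $(g,s)\mapsto g$ therefore give two
maps
$$
\mathbf a,\mathbf p:\ [V_0/(G_0\times\Gm)]\to[V_0/G_0].
$$
For a $G_0$-equivariant complex $C$ on $V_0$, we set
$$
\Psi(C)=\bigoplus_n\Hom\bigl(\tau,\ \pH^n(\mathbf p_*\mathbf a^*C)\bigr).
$$
It is a graded module over $H^\bullet(B\Gm)=\CC[z]$, where $\deg z=2$.

If $C$ is perverse, then $\mathbf a^*C=\mathbf p^*C$ because $\Gm$ is connected.
Hence, for $C\in\cD_0$, the module $\Psi(C)$ is free of finite rank and
\begin{equation}\label{FIBER}
\Psi(C)/z\Psi(C)=\bigoplus_n\Hom(\tau,\pH^nC).
\end{equation}

\begin{lemma}\label{LATTICES}
Up to shifts of the grading, the $\cA\otimes\CC[z]$-modules
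$$
\cI(w)=\Psi(\Res^!\cL_w)\quad\text{and}\quad\cI^\vee(w)=\Psi(\Res^*\cL_w)
$$
are, respectively, induced and coinduced from the $\cA_0$-module $\si[z]$.
\end{lemma}

{\em Proof.} The group $\xi(\Gm)$ acts trivially on $Z^0_w$, so
$\mathbf a^*\cL^0_w=\mathbf p^*\cL^0_w$. It also acts trivially on the
correspondences that define the generators ($b$), ($c$) of $\cA_0$. Therefore
$\mathbf a^*$ and $\mathbf p^*$ agree on these generators. The Chern class
$b\in\La$ is taken by $\mathbf a^*$ to $b+\xi(b)z$. Thus $\Psi(\cL^0)=\si[z]$,
where $\cL^0=\bigoplus_w\cL_w^0$.

For $C\in\cD_0$, the natural maps
$$
\Hom^\bullet(\cL^0,C)\otimes_{\cA_0}\si[z]\to\Psi(C)\to
\Hom_{\cA_0}\bigl(\Hom^\bullet(C,\cL^0),\si[z]\bigr)
$$
are isomorphisms, since this holds for $C=\cL^0$. Let us apply the first one to
$\Res^!\cL_w$ and the second one to $\Res^*\cL_w$. It remains to use the
adjunctions and Lemma \ref{INDRES}. \sq

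\subsection{The Fourier transform}
Let $N=V_+\oplus V_-^*$ and $r=\dim V_-$. All weights of $\xi$ in $N$ are
positive. Let $\theta:V_0\times N\to V_0$ be the projection, $i$ its zero
section and $j$ the embedding of the complement of the zero section.

For a $G_0$-equivariant complex $F$ on $V$, let $\widehat F$ be its
Fourier--Deligne transform along $V_-$. It is a complex on $V_0\times N$. This
transform preserves perversity and purity, and it exchanges integration with
restriction to zero \cite{La}. Also, $\theta_!=i^!$ and $\theta_*=i^*$ on
equivariant complexes, since $\xi$ contracts $N$ to zero; see \cite{Br}.
Therefore
\begin{equation}\label{FOURIER}
i^!\widehat F=\Res^*F[-r],\qquad i^*\widehat F=\Res^!F[r],
\end{equation}
functorially in $F$. The canonical morphism $i^!\to i^*$ gives a natural map
$$
\varphi_F:\ \Psi(i^!\widehat F)\to\Psi(i^*\widehat F).
$$

\begin{proposition}\label{LEFSCHETZ}
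For $F$ from (\ref{DECOMP}), the map $\varphi_F$ is injective. The
$\CC[z]$-module $\Psi(i^*\widehat F)$ has a homogeneous basis $\{v_k\}$ of
degrees $n_k\le0$ such that $\{z^{-n_k}v_k\}$ is a basis of the image of
$\varphi_F$.
\end{proposition}

{\em Proof.} The perverse sheaf $\widehat F$ is pure, so it suffices to consider
one of its simple summands $E$. By (\ref{FOURIER}) and Lemma \ref{INDRES}, the
complexes $i^!E$ and $i^*E$ belong to $\cD_0$. If $E$ is supported on $V_0$,
then $i^!E=i^*E$ is perverse and the claim holds with all $n_k=0$.

Otherwise, $i^*E$ lies in the perverse degrees $\le-1$ and $i^!E$ lies in the
perverse degrees $\ge1$. Consider the triangle
$$
i^!E\to i^*E\to C,\qquad C=i^*j_*j^*E=(\theta j)_*j^*E .
$$
Upon forgetting the $G_0$-equivariance, $\mathbf p_*\mathbf a^*C$ is the direct
image of $j^*E$ under
$$
V_0\times[(N\setminus0)/\Gm]\to V_0\times\mathbb P\to V_0 .
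$$
Here $\mathbb P$ is the weighted projective space of $N$. The direct image under
the first map is $\overline E[1]$ for a pure perverse sheaf $\overline E$.
Indeed, locally it is a direct summand of a finite direct image from the slice
where one homogeneous coordinate equals $1$. The class $z$ is a nonzero rational
multiple of an ample class on $\mathbb P$.

The relative hard Lefschetz theorem \cite[5.4.10]{BBD} applies to the second
map. The perverse cohomology sheaves of $\mathbf p_*\mathbf a^*C$ are
semisimple, and $z^k$ is an isomorphism from the degree $-1-k$ to the degree
$-1+k$ for all $k\ge0$. Both properties then hold equivariantly. Consequently,
\begin{equation}\label{STRINGS}
\Psi(C)=\bigoplus_k\bigl(\CC[z]/z^{d_k}\bigr)\,\bar v_k,\qquad
\deg\bar v_k=-d_k\le-1 .
\end{equation}

All terms of the long exact s-equence of perverse cohomology for
$\mathbf p_*\mathbf a^*$ of our triangle are semisimple. So it remains exact
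after applying $\Hom(\tau,-)$. The connecting map vanishes, because $\Psi(C)$ is
a torsion module and $\Psi(i^!E)$ is free. We obtain
$$
0\to\Psi(i^!E)\to\Psi(i^*E)\to\Psi(C)\to0 .
$$

By (\ref{FIBER}), the first module lives in positive degrees and the second is
generated in negative degrees. Hence $\Psi(i^!E)\subset z\Psi(i^*E)$. It follows
that homogeneous lifts $v_k$ of the $\bar v_k$ form a basis of $\Psi(i^*E)$. By
(\ref{STRINGS}), the submodule $\Psi(i^!E)$ is spanned by the $z^{d_k}v_k$. \sq

\subsection{Proof of the Main Theorem}
By naturality, the maps $\varphi_{\cL_w}$ form a homomorphism of
$\cA\otimes\CC[z]$-modules $\varphi:\cI^\vee\to\cI$. Here we use the gradings
from (\ref{FOURIER}). By Proposition \ref{LEFSCHETZ}, $\varphi$ is invertible
over $K$. Let us extend the scalars from $\CC[z]$ to $\cO$. Then $\cI$ becomes
$I_z$, by Proposition \ref{LOCAL} and Lemma \ref{LATTICES}.

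The coinduced module $\cI^\vee$ has the $\cA_0$-linear evaluation map
$\mathrm{ev}$ to $\si_z$. An element $x\in\cI^\vee_K$ belongs to $z^n\cI^\vee$ if
and only if $\mathrm{ev}(\cA x)\subset z^n\si_z$. The composition
$\mathrm{ev}\circ\varphi^{-1}$, extended by zero to the weights outside
$\cW_\xi\ga$, is a nonzero $\cH_\xi$-homomorphism $I_K\to\si_K$. It is
proportional to $\ep$ by (\ref{UNIQUE}). Thus, after a shift of the numbering,
$$
I^n_z=\cI\cap z^n\varphi(\cI^\vee).
$$

Using (\ref{DECOMP}), $\varphi_{\cL_w}=\bigoplus_F\mathrm{id}\otimes\varphi_F$
on $\bigoplus_FL_F(w)\otimes\Psi(i^!\widehat F)$. In the basis from Proposition
\ref{LEFSCHETZ}, the intersection above is spanned by the spaces
$L_F(w)\otimes z^{\max(0,\,n-n_k)}v_k$. Modulo $z$, exactly the $v_k$ with
$n_k\ge n$ survive. By (\ref{FIBER}),
\begin{equation}\label{FILTR}
I^n(w)=\bigoplus_FL_F(w)\otimes\bigoplus_{d\ge n}
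\Hom\bigl(\tau,\pH^{d+r}\Res^!F\bigr).
\end{equation}

The morphisms of positive degree between the sheaves $F$ increase $d$, so they
act as zero on $I^n/I^{n+1}$. We arrive at an isomorphism of $\cA$-modules
\begin{equation}\label{LAYERS}
I^n/I^{n+1}\ \simeq\ \bigoplus_FL_F\otimes
\Hom\bigl(\tau,\pH^{n+r}\Res^!F\bigr).
\end{equation}
There are finitely many $F$ and the complexes are bounded, which gives (i).

The groups $G_0,G_+$ and the spaces $V_0,V_\pm$ depend only on $\cW_\xi$. So do
the identification of $I(w)$ with $\bigoplus_d\Hom(\tau,\pH^d\Res^!\cL_w)$ and
formula (\ref{FILTR}). This gives (ii). \sq

\rmk
For $GL_n$ and $t\ne1$, the space $V$ consists of representations of a union of
linear or cyclic quivers, and $\Res^*$ is the restriction functor from
\cite[9.2]{Lu2}. Then (\ref{LAYERS}) says that the multiplicities in the layers
of any product of irreducible modules are the coefficients of the product of the
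corresponding elements of the dual canonical basis.

\section{Applications}

\subsection{The fusion procedure}\label{sec:FUS}
Let $\cH$ be an AHA. We write $\cH_J$ for $\cH_\xi$, where
$J=\{i\mid\xi(\al_i)=0\}$. The {\em intertwiners}
$$
\Phi_i=T_i-t_{\al_i}+c_{\al_i}=c_{\al_i}s_i
$$
satisfy the braid relations. Their product along a reduced decomposition of $w$
is $\Phi_w=w\prod_{\al\in\la(w)}c_{-\al}$.

Suppose that $w$ takes the roots $\al_j$, $j\in J$, to simple roots, with the
set of indices $wJ$. Conjugation by $w$ identifies $\cH_J$ with $\cH_{wJ}$ and
$\si_z$ with a module $w\si_z$. The set $\la(w^{-1})$ is stable under $s_j$ for
$j\in wJ$, and $w\xi$ does not vanish on it. So we obtain an isomorphism
$$
A_w:\ I_K\to\cH\otimes_{\cH_{wJ}}w\si_K,\qquad
h\otimes v\mapsto h\,\Phi_{w^{-1}}\otimes v .
$$
These operators are multiplicative when the lengths add.

Now let $w=w_0w_0^J$, where $w_0$ and $w_0^J$ are the longest elements of $W$
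and $\cW_\xi$. We set $I'_z=\cH\otimes_{\cH_{wJ}}w\si_z$. The {\em fusion
operator} $I\to I'_z/zI'_z$ is the first nonzero coefficient of the Laurent
expansion of $A_w$.

\begin{corollary}\label{FUSION}
The image of the fusion operator is semisimple for every irreducible $\si$. Its
kernel does not depend on the choice of $\xi$ for a given $J$.
\end{corollary}

{\em Proof.} It suffices to check that
\begin{equation}\label{FUSFIL}
I_z^n=\{v\in I_z\mid A_wv\in z^nI'_z\}.
\end{equation}
Then the image is the first nonzero layer, and the Main Theorem applies.

One has $I'_z=\bigoplus_uT_u\otimes w\si_z$ over the minimal coset
representatives $u$; the longest of them is $w^{-1}$. By (\ref{PBW}), the
coefficient of $T_{w^{-1}}$ is an $\cH_J$-homomorphism $\ep':I'_z\to\si_z$. The
leading term of $\Phi_{w^{-1}}$ is $T_{w^{-1}}$, so $\ep'A_w=\ep$ by
(\ref{UNIQUE}).

Let $x\in I'_z$ be nonzero modulo $z$. Take $u$ of maximal length among those
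whose coefficient $x_u$ is nonzero modulo $z$. Then
$\ep'(T_{w^{-1}u^{-1}}x)\equiv x_u$. Hence $x\in z^nI'_z$ is equivalent to
$\ep'(\cH x)\subset z^n\si_z$ for any $x\in I'_K$, which gives (\ref{FUSFIL}).
\sq

\subsection{Reduction to rank one}
By \cite{De}, there is a decomposition $w_0w_0^J=w_s\cdots w_1$, where the
lengths add and
$$
w_k=w_0^{J_k\cup\{i_k\}}w_0^{J_k},\qquad i_k\notin J_k,\qquad
J_1=J,\quad J_{k+1}=w_kJ_k .
$$
Let us fix one such decomposition. We set $\si_k=w_{k-1}\cdots w_1\si$ and
$$
M_k=\cH_{J_k\cup\{i_k\}}\otimes_{\cH_{J_k}}\si_k .
$$
The operator $A_{w_k}$ is induced from the analogous operator on the deformation
of $M_k$. Let $d_k$ be the difference between the greatest and the smallest
exponents of its elementary divisors over $\cO$.

\begin{corollary}\label{RANKONE}
(i) The Loewy length of $I$ is at most $1+\sum_kd_k$.

(ii) If all $M_k$ are irreducible, then $I$ is semisimple.

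(iii) The module $I$ is irreducible if and only if it is indecomposable and all
$M_k$ are irreducible.
\end{corollary}

{\em Proof.} The exponents of $A_{w_s}\cdots A_{w_1}$ lie in an interval of
length $\sum d_k$. By (\ref{FUSFIL}), they are the numbers of the nonzero
layers. This gives (i). If $M_k$ is irreducible, then the leading coefficient of
its operator is injective. It is then invertible, by dimension, so $d_k=0$. This
gives (ii) and the ``if'' part of (iii).

The modules $I$ and $\cH\otimes_{\cH_{J_k}}\si_k$ are reductions of two lattices
in $I_K$, so they have the same length. The latter is induced from $M_k$. Thus
the irreducibility of $I$ implies that of $M_k$. \sq

\rmk
Indecomposability cannot be omitted in (iii). Take $R=D_4$, a real $t>1$, $J$ of
type $A_2$, and the Steinberg module $\si$ with the trivial central twist. There
are three $M_k$. They are of type $A_3$ and unitarily induced, so they are
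irreducible. However, $I$ is the tempered module attached to the nilpotent class
$(3,3,1,1)$, and it has two irreducible summands \cite{KL}. This is the
embedding $A_2\subset D_4$ that carries the simplest simply-laced non-gatherable
triple.

\subsection{Reductive \texorpdfstring{$p$}{p}-adic groups}
Let $\mathbf G$ be the group of points of a connected reductive group over a
non-archimedean local field. Let $\mathbf P$ and $\overline{\mathbf P}$ be
opposite parabolic subgroups with the Levi factor $\mathbf M$. We fix an
irreducible smooth complex representation $\pi$ of $\mathbf M$ and a rational
character $\chi$ of $\mathbf M$ that is strictly dominant for $\mathbf P$.

The standard intertwining operator between the normalized inductions
$$
A(z):\ \Ind_{\mathbf P}^{\mathbf G}(\pi|\chi|^z)\to
\Ind_{\overline{\mathbf P}}^{\mathbf G}(\pi|\chi|^z)
$$
is meromorphic in $z$ \cite[IV]{Wa}. Its expansion at $z=0$ defines the Jantzen
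filtration of $\Ind_{\mathbf P}^{\mathbf G}\pi$, as in (\ref{FUSFIL}).

\begin{theorem}\label{PADIC}
(i) The layers of this filtration are semisimple. In particular, so is the image
of the leading coefficient of $A(z)$.

(ii) Assume that $\Ind_{\mathbf P\cap\mathbf L}^{\mathbf L}\pi$ is irreducible
for every Levi subgroup $\mathbf L$ in which $\mathbf M$ is a maximal proper
Levi subgroup. Then $\Ind_{\mathbf P}^{\mathbf G}\pi$ is semisimple.
\end{theorem}

{\em Proof.} We use the following theorem of Solleveld \cite[\S\S7--8]{So}. Fix
a unitary cuspidal representation of a Levi subgroup of $\mathbf M$ such that
the cuspidal support of $\pi$ is its twist by a positive unramified character.
Consider the representations of $\mathbf G$ of finite length whose constituents
have their cuspidal supports among such twists. Their category is equivalent to
that of the finite-dimensional modules with real weights over a twisted crossed
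product $\mathbb H\rtimes\CC[\Gamma,\natural]$. Here $\mathbb H$ is a graded
Hecke algebra with real parameters $k_\al$, and $\Gamma$ is a finite group
preserving its positive roots.

The equivalence comes from an isomorphism of analytic localizations that
identifies unramified characters with weights via the logarithm. It takes
$\Ind_{\mathbf P}^{\mathbf G}$ to the induction from the analogous algebra for
$\mathbf M$. The latter is $\mathbb H_\xi\rtimes\CC[\Gamma_\xi,\natural]$, where
$\xi$ is the dominant vector $\log|\chi|$. Rescaling $z$, we may assume that
$\xi$ is integral.
\smallskip

First, let us check that the Main Theorem holds for these algebras. The proof of
Proposition \ref{LOCAL} applies to $\mathbb H$, with $c_\al=(\al+k_\al)/\al$. At
a real weight $\ga$, it gives the same category $\cA$ as for the AHA with
$t_\al=e^{k_\al}$ at the weight $e^\ga$. This settles the case of an irreducible
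root system. For a reducible one, $\mathbb H$, $\si$ and $\ep$ are tensor
products. Using the Smith normal form, the layers are direct sums of tensor
products of layers.

For the crossed product, the restriction of $\si$ to $\mathbb H_\xi$ is
semisimple. The restriction of $I_z$ to $\mathbb H$ is the direct sum of the
twists of $\mathbb H\otimes_{\mathbb H_\xi}\si_z$ by $g\in\Gamma/\Gamma_\xi$.
The map $\ep$ vanishes on the summands with $g\notin\Gamma_\xi$, since then
$g\xi$ is dominant and different from $\xi$. So the filtration (\ref{JF}) is the
direct sum of the filtrations of the summands. Its layers are semisimple over
$\mathbb H$, and hence over the crossed product, by averaging over $\Gamma$.
\smallskip

Second, let $\si$ correspond to $\pi$. The representations $\pi|\chi|^z$ over
$\cO/z^k$ correspond to a free $\cO$-deformation of $\si$ whose weights are
those of $\si$ translated by $z\xi$. This deformation is $\si_z$. Indeed, after
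the opposite twist it becomes a deformation over a finite-dimensional quotient
algebra. Its generic fiber is irreducible because the special one is, so the
radical of this algebra acts as zero. Deformations over a semisimple algebra are
trivial.

By the two adjointness theorems for the Jacquet functor,
$\Ind_{\overline{\mathbf P}}^{\mathbf G}$ is right adjoint to the right adjoint
of $\Ind_{\mathbf P}^{\mathbf G}$. So it corresponds to the coinduction. Then
$A(z)$, multiplied by a power of $z$, corresponds to a nonzero homomorphism from
$I_z$ to the module coinduced from $\si_z$. By (\ref{UNIQUE}), it defines the
filtration (\ref{JF}) up to a shift. This proves (i).
\smallskip

The operator $A(z)$ is a product of operators induced from the subgroups
$\mathbf L$ \cite[IV]{Wa}. The source and the target of each operator for
$\mathbf L$ have the same length at $z=0$. Under the assumption from (ii), both
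are irreducible, so the leading coefficient is invertible. Hence the filtration
has only one layer. \sq

For instance, let $\pi_1,\ldots,\pi_s$ be irreducible representations of general
linear groups and let $\pi_0$ be one of a symplectic or odd special orthogonal
group. Then $\pi_1\times\cdots\times\pi_s\rtimes\pi_0$ is semisimple provided
that all
$$
\pi_i\times\pi_j,\qquad \pi_i\times\pi_j^\vee\quad(1\le i<j\le s),\qquad
\pi_i\rtimes\pi_0\quad(1\le i\le s)
$$
are irreducible. In the planar language of \cite{CS}, these are the crossings of
two bunches of lines before and after a reflection, and the reflection of one
bunch through the horizontal bunch.

\subsection{The polynomial representation}
Let $\cH$ be a DAHA, $\xi(P)=0$ and $\xi(\de)=m$. Then $\cW_\xi=W$. Let $\si$ be
the one-dimensional module where $T_i=t_{\al_i}$ for $i>0$ and $X_b$ acts by the
standard value $\prod_{\al\in R_+}t_\al^{-(b,\al^\vee)/2}$.

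The Fourier automorphism of DAHA fixes $q$ and these $T_i$, and it sends $X_b$
to $Y_b^{-1}$. It identifies $I$ with the {\em polynomial representation}
$\mathcal V=\CC[P]$; see \cite[3.2]{C2}. Our deformation replaces $q$ by
$qe^{mz}$ and leaves $t$ unchanged.

The functional $\ep(f)=\langle f\rangle$ is now the coefficient of $1$ in the
expansion of $f$ in the nonsymmetric Macdonald polynomials for $qe^{mz}$.
Equivalently, it is the constant term of $f$ times the normalized Macdonald
measure. Let $\mathcal V^n$ consist of the values at $z=0$ of those
$f\in\cO[P]$ for which $\langle fg\rangle\in z^n\cO$ for all $g\in\CC[P]$.

\begin{corollary}\label{POLY}
Let $t_\al\in\CC^*$ be arbitrary and suppose that $q$ is not a root of unity.
The subspaces $\mathcal V^n$ form a finite filtration of $\mathcal V$ by
DAHA-submodules with semisimple quotients. Its last nonzero term is irreducible.
\end{corollary}

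{\em Proof.} Each element of DAHA is a sum of products $hg$, where $h$ is in the
subalgebra generated by $Y_b$ and $T_i$ for $i>0$, and $g\in\CC[P]$. So
$\{\mathcal V^n\}$ is the filtration (\ref{JF}), and the Main Theorem applies.
Submodules of $\mathcal V$ are ideals of the domain $\CC[P]$. Hence any two
nonzero ones intersect, and a nonzero semisimple submodule is irreducible. \sq

A Jantzen-type filtration of $\mathcal V$ is mentioned in \cite{C3} as a tool
for decomposing it. For $GL_n$, the composition series was conjectured by
Kasatani and found by Enomoto \cite{En}.

\end{document}
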